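\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb,enumerate,hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\GG{\mathbb{G}}
\newcommand\HH{\mathbb{H}}
\newcommand\SO{\mathrm{SO}}
\newcommand\so{\mathfrak{so}}
\newcommand\lieh{\mathfrak{h}}
\newcommand\liem{\mathfrak{m}}
\newcommand\calH{\mathcal{H}}
\newcommand\calP{\mathcal{P}}
\newcommand\calA{\mathcal{A}}
\newcommand\bs{\backslash}
\newcommand\ext[1]{{\wedge}^{#1}}
\newcommand\abs[1]{\left|#1\right|}
\newcommand\norm[1]{\left\Vert#1\right\Vert}
\DeclareMathOperator{\diag}{diag}
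\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Quantum limits via Kneser neighbours]{Arithmetic quantum limits for hyperbolic $4$-manifolds via Kneser neighbours}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Shem-Tov and Silberman proved that arithmetic quantum limits on a congruence
quotient of hyperbolic $4$-space are built from the uniform measure and from
measures on totally geodesic hypersurfaces. We give a short proof, which also
shows that the hypersurfaces do not occur. Amplification and induction over
subvarieties are replaced by one elementary inequality for the $p$-neighbour
operators.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Background}
The quantum unique ergodicity conjecture of Rudnick and Sarnak \cite{RS}
predicts that the $L^2$-mass of Laplace eigenfunctions on a negatively curved
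manifold equidistributes as the eigenvalue grows. Lindenstrauss \cite{Lin}
proved this for Hecke--Maass forms on congruence surfaces by combining a
measure classification theorem with the entropy bound of \cite{BL}. In the
noncompact case his limit is a multiple of the volume, and Soundararajan
\cite{Sound} showed that the multiple is $1$. Silberman and Venkatesh
\cite{SV1,SV2} extended the strategy to other groups, and Shem-Tov and
Silberman \cite{SS3} carried it out for hyperbolic $3$-manifolds.

In dimension $4$, Shem-Tov and Silberman \cite{SS4} proved that every limit is
a combination of the volume and of measures on totally geodesic hypersurfaces.
They verify the hypotheses of a theorem of Einsiedler and Lindenstrauss
\cite{EL} by means of Marshall's amplifiers for small subgroups \cite{Mar}, an
induction over real subvarieties of $\SO(1,4)$, and a classification of the
stabilizers of those subvarieties. Hypersurfaces escape this method because
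$\SO(1,3)$ is not small. De Faveri and Shem-Tov \cite{dFS2} have since excluded
them for Pitale lifts, using \cite{SS4} and a further amplifier. They mention
work in progress with Marshall on general Hecke--Maass forms.

This paper gives a direct verification of the hypotheses of \cite{EL}. One of
its steps excludes the hypersurfaces, for arbitrary Hecke eigenfunctions, at no
extra cost.

\subsection{Statement of results}
The setting is that of \cite{SS4}. Put
$$Q=2x_0x_1+x_2^2+x_3^2+x_4^2,\qquad \GG=\SO(Q),\qquad G=\GG(\R),\qquad
\Gamma=\GG(\Z),$$
and give $X=\Gamma\bs G$ its invariant probability measure $dx$. The
centralizer of
$$A=\{\diag(t,t^{-1},1,1,1)\mid t>0\}$$
is $AM$, where $M=\{\pm I_2\}\times\SO(3)$. With $K=G\cap\SO(5)$, the space
$Y=X/K$ is a quotient of $\HH^4$. The Hecke algebra $\calH$ is recalled in
Section~\ref{sec:hecke}. For a unit vector $\phi\in L^2(X)$ write
$\mu_\phi=\abs{\phi}^2dx$. As in \cite{SS4}, a \emph{limit of Hecke
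eigenfunctions} is a weak-$*$ limit of measures $\mu_{\phi_j}$ in which each
$\phi_j$ is an eigenfunction of $\calH$.

\begin{thm}\label{main1}
Let $\phi_j\in L^2(Y)$ be unit vectors which are eigenfunctions of $\calH$ and
of the Laplacian, with Laplace eigenvalues tending to infinity. Then every
weak-$*$ limit point of the measures $\abs{\phi_j}^2d\vol$ is a constant
multiple of the Riemannian volume.
\end{thm}

Given such a limit point, the microlocal lift of \cite{SV1} provides an
$A$-invariant limit of Hecke eigenfunctions on $X$ which projects to it. So
Theorem~\ref{main1} is a consequence of the next statement.

\begin{thm}\label{main2}
Every $A$-invariant limit of Hecke eigenfunctions on $X$ equals $c\,dx$ for
some $0\le c\le1$.
\end{thm}

\begin{rem}
Theorems 1 and 2 of \cite{SS4} have the same hypotheses. Their conclusions
allow additional components, on hypersurfaces and on certain orbits of groups
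isomorphic to $\SO(1,3)$ respectively. They are therefore contained in the
theorems above.
\end{rem}

\subsection{Discussion}
\subsubsection{Proof ideas}
View $X$ as a space of lattices. The only Hecke operator needed at a prime $p$
is the sum $T_p$ over the roughly $p^3$ Kneser neighbours of a lattice.

Suppose that the short Hecke paths from a set $E\subset X$ back to itself all
preserve an integral vector ($k=1$) or bivector ($k=2$) $\xi$. The lattices
near $E$ in the Hecke graph can then be sorted by the denominator of $\xi$.
Let $E_p$ consist of those within two $p$-steps of $E$ in which $\xi$ is not
$p$-integral. The sets $E_p$ are disjoint. Most neighbours of a point of $E$
lie in $E_p$ and have no second neighbour in $E$. Evaluating the equation
$T_p\phi=\lambda\phi$ at these neighbours gives, whatever $\lambda$ is,
$$\mu_\phi(E_p)\gg p^{k-2}\mu_\phi(E)^2.$$
The left sides sum to at most $1$. For $k=2$ this is a power saving, and it
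yields positive entropy. For $k=1$ it is just enough, because
$\sum1/p=\infty$. Together the two cases show that a limit gives no mass to
the set $Z$ of frames whose geodesic is orthogonal to a rational vector. This
one set contains both the exceptional points of the Einsiedler--Lindenstrauss
theorem and all the non-uniform measures in its conclusion.

The overall plan is that of \cite{Lin,SS4}. The use of a point with exactly
one Hecke neighbour in a given set comes from the separation argument of
Rudnick and Sarnak \cite{RS}. Hecke translates are sorted by a $p$-adic
valuation in \cite{dFS1}, in an estimate for Fourier coefficients. The
principle that near-returns with small denominators lie in a rational subgroup
is from \cite{BL,SV2}. What is new here is Proposition~\ref{machine} and its
application to $Z$.

\subsubsection{Strengthening the result}
We do not address whether $c=1$. For Hecke--Maass forms on
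$\mathrm{SV}_2(\Z)\bs\HH^4$, escape of mass is ruled out in \cite{dFS1}. In
$\HH^n$ the count for vectors would give $p^{3-n}$ in place of $1/p$, so the
argument for hypersurfaces stops at $n=4$.

\subsection{Plan of the paper}
For an odd prime $p$ put $G_p=\GG(\Q_p)$, $K_p=\GG(\Z_p)$ and
$$\tilde X=\GG(\Z[1/p])\bs(G\times G_p).$$
Let $\sigma=\diag(-1,-1,1,1,1)$, so that $A\cup\sigma A$ is the group of real
points of a maximal split torus. As in \cite{SS4}, the ergodic-theoretic input
is the following case of the theorem of Einsiedler and Lindenstrauss.

\begin{thm}[{\cite[Thm.\ 1.5]{EL}}]\label{thm:EL}
Let $\tilde\mu$ be a probability measure on $\tilde X$, invariant under $A$
and $\sigma$, with the following properties.
\begin{enumerate}[(I)]
\item For each Borel set $B$ and almost every $x\in B$, the set
$\{s\in G_p\mid xs\in B\}$ is unbounded.
\item Almost every $A$-ergodic component has positive entropy for a nontrivial
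$a\in A$.
\item Almost every point has finite stabilizer in $M\times G_p$.
\end{enumerate}
Then $\tilde\mu$ is an average of homogeneous measures. Each of them is the
invariant probability measure on an orbit of a closed subgroup which contains
$A$, and which contains a finite-index subgroup of a semisimple algebraic
subgroup of $G$ of real rank $1$.
\end{thm}

Section~\ref{sec:notation} fixes notation and Section~\ref{sec:machine} proves
the non-concentration inequality. Properties (I), (II) and (III) are checked in
Sections~\ref{sec:rec}, \ref{sec:ent} and \ref{sec:few}, and
Section~\ref{sec:last} finishes the proof. No result of \cite{SS4} or
\cite{Mar} is used.

\section{Conventions and notation}\label{sec:notation}
\subsection{The quadratic space}
Let $(\cdot,\cdot)$ be the symmetric bilinear form with $(z,z)=Q(z)$, and let
$e_0,\dots,e_4$ be the standard basis of $\R^5$. Put $P=\R e_0\oplus\R e_1$.
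Its orthogonal complement $P^\perp$ is positive definite. Bivectors act as
skew-adjoint maps by
$$(v\wedge w)z=(w,z)v-(v,z)w.$$
This identifies $\ext2\R^5$ with the Lie algebra of $G$. The natural action
$\xi\mapsto g.\xi$ becomes conjugation, and elements of $\ext2\Z^5$ become
integer matrices. We have $A=\exp(\R\omega)$, where
$$\omega=e_0\wedge e_1=\diag(1,-1,0,0,0).$$
We write $\pi\colon G\to X$ for the projection and $\norm{\cdot}$ for the
Euclidean operator norm of a matrix. Implied constants are absolute unless
stated otherwise.

\subsection{Lattices}
A \emph{lattice} will mean a self-dual lattice in $(\R^5,Q)$, and
$L_p=L\otimes\Z_p$. All unimodular lattices of signature $(4,1)$ are isometric
\cite[Ch.\ V]{Serre}, and $\det(-I_5)=-1$. Hence
$\Gamma g\mapsto g^{-1}\Z^5$ identifies $X$ with the set of lattices.

Let $p$ be an odd prime. Lattices $L,L'$ are \emph{$p$-neighbours} if
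$L\cap L'$ has index $p$ in both. In that case $pL'\subset L$, and the
completions at all other primes agree. We use Kneser's description of
neighbours (\cite{Kne}; see also \cite[Ch.\ 3]{CL}). The $p$-neighbours of $L$
are in bijection with the $d=p^3+p^2+p+1$ isotropic lines of $L/pL$. If $L'$
corresponds to the line $\ell$, then
\begin{equation}\label{eq:nbr}
L_p=\Z_pu\oplus D\oplus\Z_pu^*,\qquad
L'_p=\Z_pp^{-1}u\oplus D\oplus\Z_ppu^*,
\end{equation}
where $u,u^*$ are isotropic, $(u,u^*)=1$, the module $D$ is orthogonal to both,
and $u$ reduces to a generator of $\ell$.

\subsection{Hecke operators}\label{sec:hecke}
The map $(g,s)\mapsto g^{-1}(\Z[1/p]^5\cap s\Z_p^5)$ identifies $\tilde X/K_p$
with $X$. For a measure $\mu$ on $X$, let $\tilde\mu$ denote its
$K_p$-invariant lift to $\tilde X$. Give $K_p$ volume $1$. A compactly
supported bi-$K_p$-invariant function $\tau$ on $G_p$ acts on $L^2(X)$ by
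$$\tau\star f(x)=\int_{G_p}f(xs)\tau(s)\,ds.$$
These operators commute with $G$. The algebra $\calH$ is generated by them as
$p$ ranges over the primes exceeding some $p_0$. Increasing $p_0$ only weakens
our hypotheses, so we take it to be large. The characteristic function of
$K_p\diag(p^{-1},p,1,1,1)K_p$ acts as the self-adjoint operator
$$T_pf(L)=\sum_{L'\text{ a $p$-neighbour of }L}f(L').$$

\section{Non-concentration of Hecke eigenfunctions}\label{sec:machine}
Throughout this section $k\in\{1,2\}$ and $0\ne\xi\in\ext k\Z^5$. Attach to a
vector or bivector $\xi$ the quadratic form
$$q_\xi(z)=\begin{cases}(\xi,z)^2&k=1,\\ Q(\xi z)&k=2.\end{cases}$$
The same definition applies modulo $p$. This form is always degenerate, since a
skew-adjoint map has even rank.

\subsection{Counting neighbours}
Fix an odd prime $p$. In this subsection all lattices lie in $\Q^5$ and
``neighbour'' means $p$-neighbour.

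\begin{defn}
The \emph{height} $h_p(L)$ is the least integer $h$ with
$p^h\xi\in\ext kL_p$. We call $L$ \emph{regular} if, for this $h$, the form
induced by $q_{p^h\xi}$ on $L/pL$ is nonzero.
\end{defn}

\begin{lem}\label{count}
The heights of neighbouring lattices differ by at most $1$. Moreover:
\begin{enumerate}[(a)]
\item Any lattice $L$ has $O(p^{3-k})$ neighbours that are not higher than $L$.
\item A regular lattice has at most one lower neighbour.
\item All but $O(p^2)$ neighbours of a regular lattice are higher and regular.
\item If $L$ is regular, there are $O(p^{5-k})$ paths $L,L',L''$ with
$h_p(L'')=h_p(L)$.
\end{enumerate}
\end{lem}

\begin{proof}
Scale $\xi$ by a power of $p$ so that $h_p(L)=0$, and let a bar denote
reduction modulo $p$. For a neighbour $L'$ as in \eqref{eq:nbr}, write
$$\xi=u\wedge\alpha+\beta+u^*\wedge\alpha^*,\qquad
\alpha,\alpha^*\in\ext{k-1}D.$$
Here $\beta\in D$ if $k=1$, and $\beta\in\Z_p\,u\wedge u^*\oplus\ext2D$ if
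$k=2$. With respect to $p^{-1}u$ and $pu^*$ the three components become
$p\alpha$, $\beta$ and $p^{-1}\alpha^*$. Hence $h_p(L')\le1$, with equality
exactly when $\bar\alpha^*\ne0$. Exchanging the roles of $L$ and $L'$ gives
$h_p(L')\ge-1$. With the convention $Q(\alpha)=\alpha^2$ for scalars, we have
\begin{equation}\label{eq:q}
q_\xi(u)=Q(\alpha^*),\qquad q_{u\wedge\alpha}(z)=Q(\alpha)(u,z)^2.
\end{equation}
Indeed, for $k=1$ we have $(\xi,u)=\alpha^*$. For $k=2$ we have
$\xi u\in\Z_pu-\alpha^*$ and $(u\wedge\alpha)z=(\alpha,z)u-(u,z)\alpha$.

(a) We count the isotropic lines for which $\bar\alpha^*=0$. If $k=1$ they lie
in the hyperplane $\bar\xi^\perp$. If $k=2$ they are eigenlines of
$\bar\xi\neq0$. There are at most five eigenspaces. The kernel has dimension at
most $3$, and the others are totally isotropic, so have dimension at most $2$.
Since $Q$ does not vanish identically on a subspace of dimension $3$, a
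hyperplane contains $O(p^2)$ isotropic lines and an eigenspace contains $O(p)$.

(b) If $L'$ is lower then $\bar\beta=\bar\alpha^*=0$. By \eqref{eq:q} and
regularity, $q_{\bar\xi}$ is then a nonzero multiple of $(\bar u,z)^2$. This
determines the line through $\bar u$, and hence $L'$.

(c) Suppose that $q_{\bar\xi}(\bar u)\ne0$, that is, $Q(\bar\alpha^*)\ne0$.
Then $L'$ is higher, and $p\xi\equiv pu^*\wedge\alpha^*$ modulo $p\ext kL'_p$.
The second formula in \eqref{eq:q}, applied in $L'$, shows that $L'$ is regular.
It remains to count the points of $\mathbb P^4(\mathbb F_p)$ with
$Q=q_{\bar\xi}=0$. The form $Q$ is nondegenerate and absolutely irreducible,
while $q_{\bar\xi}$ is nonzero and degenerate. So these equations define a
surface of degree at most $4$, and such a surface has $O(p^2)$ points
\cite[Lem.\ 1]{LW}.

(d) By (b), at most $d$ of the paths have $L'$ lower than $L$. By (b) applied
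to $L'$, at most $d$ have $L'$ higher and regular. By (c) there are $O(p^2)$
other choices of $L'$. For each of them $L''$ is not higher than $L'$, so (a)
leaves $O(p^{3-k})$ choices of $L''$.
\end{proof}

\subsection{The non-concentration inequality}
Say that a matrix $\gamma$ has \emph{denominator at most $n$} if $m\gamma$ is
integral for some integer $1\le m\le n$.

\begin{prop}\label{machine}
Let $U\subset G$ be open and let $N\ge1$. Suppose that $\gamma.\xi=\pm\xi$ for
every $\gamma\in UU^{-1}$ of denominator at most $N^4$. Let $\calP$ be the set
of primes $p_0<p\le N$ with $q_\xi\not\equiv0\pmod p$. Then every Hecke
eigenfunction $\phi$ of norm $1$ satisfies
$$\mu_\phi(\pi(U))^2\sum_{p\in\calP}p^{k-2}\ll1.$$
The same bound holds for every limit of Hecke eigenfunctions.
\end{prop}

\begin{proof}
The last assertion follows from the first because $\pi(U)$ is open. For
$p\in\calP$ the lattice $\Z^5$ is regular and has height $0$. For a lattice
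$L\subset\Q^5$ consider the open set
$$[L]=\{g^{-1}L\mid g\in U\}\subset X,$$
and put $E=[\Z^5]=\pi(U)$. The neighbours of $g^{-1}L$ are the lattices
$g^{-1}L'$ with $L'$ a neighbour of $L$.

\emph{Step 1: heights separate the sets $[L]$.} Suppose that $L$ and $L'$ are
joined to $\Z^5$ by paths of total length at most $4$, each step being to a
$p$-neighbour for some $p\in\calP$. We claim that
\begin{equation}\label{eq:sep}
[L]\cap[L']\ne\emptyset\quad\Longrightarrow\quad
h_p(L)=h_p(L')\text{ for all }p\in\calP.
\end{equation}
If the sets meet, then $L=\gamma L'$ with $\gamma\in UU^{-1}$. The first path
and the $\gamma$-image of the second join $\Z^5$ to $\gamma\Z^5$. So $\gamma$
has denominator at most $N^4$, whence $\gamma.\xi=\pm\xi$, and
\eqref{eq:sep} follows.

For $p\in\calP$, let $E_p$ be the union of the sets $[L]$ with $L$ at most two
$p$-steps from $\Z^5$ and $h_p(L)>0$. These lattices have height $0$ at the
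other primes of $\calP$. By \eqref{eq:sep}, the sets $E$ and $E_p$
$(p\in\calP)$ are pairwise disjoint.

Now fix $p\in\calP$ and write $T=T_p$. Let $F\subset E_p$ be the union of the
sets $[L]$ with $L$ a regular $p$-neighbour of $\Z^5$ of height $1$. Then:
\begin{enumerate}[(i)]
\item Each point of $E$ has at least $p^3/2$ neighbours in $F$.
\item Each point of $F$ has exactly one neighbour in $E$, and its other
neighbours lie in $E_p$.
\item For $S=E$ and for $S=F$ we have $T^21_S\le R^2$ on $S$, where
$R^2=O(p^{5-k})$.
\end{enumerate}
Statement (i) is Lemma~\ref{count}(c), as $p_0$ is large. For (ii), the only
lower neighbour of a lattice $L$ defining $F$ is $\Z^5$, by
Lemma~\ref{count}(b). For (iii), let $L$ be one of the lattices defining $S$.
If a path $g^{-1}L,g^{-1}L',g^{-1}L''$ with $g\in U$ ends in $S$, then
$h_p(L'')=h_p(L)$ by \eqref{eq:sep}, and Lemma~\ref{count}(d) applies.

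\emph{Step 2: an operator bound.} Let $S=E$ or $F$, and let $\psi\in L^2(X)$
vanish off $S$. Cauchy--Schwarz gives
$\abs{T\psi}^2\le T1_S\cdot T(\abs{\psi}^2)$ pointwise. By (iii),
$$\norm{T\psi}_2^2\le\langle T^21_S,\abs{\psi}^2\rangle\le R^2\norm{\psi}_2^2.$$
Taking adjoints, we get
\begin{equation}\label{eq:schur}
\norm{1_S\,Tf}_2\le R\norm{f}_2\qquad\text{for all }f\in L^2(X).
\end{equation}

\emph{Step 3: the eigenvalue equation.} Let $T\phi=\lambda\phi$ and
$m=\norm{1_E\phi}_2\le1$. By \eqref{eq:schur} with $S=E$ we have
$\abs{\lambda}m\le R$. By (ii),
\begin{equation}\label{eq:eigen}
1_F\,T(1_E\phi)=\lambda1_F\phi-1_F\,T(1_{E_p}\phi).
\end{equation}
At each point of $F$ the sum $T(1_E\phi)$ has a single term coming from $E$. So
the squared norm of the left side is
$$\langle1_F,T(1_E\abs{\phi}^2)\rangle=\langle T1_F,1_E\abs{\phi}^2\rangle
\ge\tfrac12p^3m^2,$$
by (i). The right side of \eqref{eq:eigen} has norm at most
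$(\abs{\lambda}+R)\norm{1_{E_p}\phi}_2$, by \eqref{eq:schur}. Therefore
$$\tfrac12p^3m^4\le(\abs{\lambda}m+Rm)^2\mu_\phi(E_p)\le4R^2\mu_\phi(E_p).$$
That is, $p^{k-2}\mu_\phi(E)^2\ll\mu_\phi(E_p)$. Sum this over $p\in\calP$ and
use the disjointness of the $E_p$.
\end{proof}

\section{Recurrence}\label{sec:rec}
From now on $\mu$ is a limit of Hecke eigenfunctions, and $\tilde X$ is formed
with a fixed prime $p>p_0$. We adapt \cite[\S8]{Lin}, using the Plancherel
measure as in the appendix of \cite{SV2}.

Let $\rho$ be the spectral measure of $T_p$ on $\ell^2(G_p/K_p)$ at the base
point. It is supported in $[-d,d]$, and for a real polynomial $r$ the kernel of
$r(T_p)$ has squared $L^2(G_p)$-norm $\int r^2d\rho$. By Macdonald's Plancherel
formula (\cite{Mac}; see also \cite[\S1.6]{CCH}), $\rho$ is the image of an
absolutely continuous measure on $(\R/2\pi\Z)^2$ under the Satake transform
$2p^{3/2}(\cos\theta_1+\cos\theta_2)$ of $T_p$. All we need is that $\rho$ has
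no atoms.

\begin{lem}\label{rec}
The measure $\tilde\mu$ has property \textup{(I)}.
\end{lem}

\begin{proof}
For $\lambda\in[-d,d]$ put $r_{\lambda,n}(t)=(1-(t-\lambda)^2/(4d^2))^n$. As
$n\to\infty$ the integrals $\int r_{\lambda,n}^2d\rho$ decrease to
$\rho(\{\lambda\})=0$, uniformly in $\lambda$ by Dini's theorem. Given
$\epsilon>0$, fix $n$ for which they are all at most $\epsilon$. The kernels of
the operators $r_{\lambda,n}(T_p)$ are supported in one compact set
$S\subset G_p$. If $T_p\phi=\lambda\phi$ then $r_{\lambda,n}(T_p)\phi=\phi$, so
Cauchy--Schwarz gives
$$\abs{\phi(x)}^2\le\epsilon\int_S\abs{\phi(xs)}^2ds.$$
Integrating against a nonnegative $f\in C_c(\tilde X)$ and passing to the
limit, we obtain
\begin{equation}\label{eq:rec}
\int f\,d\tilde\mu\le\epsilon\int_{\tilde X}\int_Sf(ys^{-1})\,ds\,d\tilde\mu(y).
\end{equation}
This is an inequality between Radon measures, so it holds for all nonnegative
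Borel $f$.

If (I) fails, there are compact sets $B\subset\tilde X$ and $C\subset G_p$ such
that $\tilde\mu(B)>0$ and such that $x,xs\in B$ implies $s\in C$. For any $y$,
the set $\{s\mid ys^{-1}\in B\}$ then lies in a translate of $C^{-1}$. So
\eqref{eq:rec} gives $\tilde\mu(B)\le\epsilon\vol(C)$ for every $\epsilon>0$, a
contradiction.
\end{proof}

\section{Positive entropy}\label{sec:ent}
Put $O_r=\{b\in G\mid\norm{b-1}<r\}$. We bound the measure of translates of the
tubes
$$B_\delta=\{b\in O_{1/2}\mid\norm{b\omega b^{-1}-\omega}<\delta\}$$
around a piece of $AM$. The bivector needed in Proposition~\ref{machine} comes
from Dirichlet's approximation theorem.

\begin{lem}\label{tube}
We have $\mu(xB_\delta)\ll\delta^{1/120}$, uniformly for $x$ in any compact
subset of $X$.
\end{lem}

\begin{proof}
Write $x=\Gamma g$ with $g$ in a compact set, on which the constants may
depend. We may assume that $N=\lfloor\delta^{-1/55}\rfloor$ is large. Put
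$U=gB_\delta$ and $\eta=g\omega g^{-1}$. Every $\gamma\in UU^{-1}$ satisfies
$\norm{\gamma}\ll1$ and $\norm{\gamma\eta-\eta\gamma}\ll\delta$.

The space $\ext2\R^5$ has dimension $10$. By Dirichlet's theorem there are an
integer $1\le t\le N^{50}$ and $\xi\in\ext2\Z^5$ with
$\norm{t\eta-\xi}\ll N^{-5}$. Hence
$$\norm{\gamma\xi-\xi\gamma}\ll t\delta+N^{-5}\ll N^{-5}
\qquad(\gamma\in UU^{-1}).$$
If $\gamma$ has denominator at most $N^4$ then so does $\gamma\xi-\xi\gamma$,
which must therefore vanish. Thus $\gamma.\xi=\xi$.

Next, $\tr\xi^2=2t^2+O(tN^{-5})$ is a positive integer of size $O(N^{100})$, so
it has $O(\log N)$ prime factors. The form $q_\xi(z)=-(\xi^2z,z)$ is nonzero
modulo every other odd prime. By Chebyshev's bound, the set $\calP$ in
Proposition~\ref{machine} has $\gg N/\log N$ elements. The proposition with
$k=2$ now gives $\mu(xB_\delta)^2\ll(\log N)/N\ll\delta^{1/60}$.
\end{proof}

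The passage from tubes to entropy is standard. We include it for completeness,
using a partition of the kind introduced by Ma\~n\'e \cite{Mane}.

\begin{cor}\label{ent}
If $\mu$ is $A$-invariant, then $\tilde\mu$ has property \textup{(II)} with
$a=\exp\omega$.
\end{cor}

\begin{proof}
The ergodic components of $\tilde\mu$ project to those of $\mu$, so it suffices
to work on $X$. Suppose that the components of entropy zero have positive total
weight. Their normalized average $\nu$ is an $a$-invariant probability measure
of entropy zero. It is at most a constant times $\mu$, so it satisfies the
bound of Lemma~\ref{tube}.

Choose a compact set $\Omega\subset X$ with $\nu(\Omega)\ge3/4$. Choose
$0<\epsilon\le1/2$ so that $b\mapsto xb$ is injective on $O_\epsilon$ for all
$x\in\Omega$. Constants below may depend on $\nu$, $\Omega$ and $\epsilon$. Let
$\Omega_m$ be the set of points of $\Omega$ whose first return to $\Omega$
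under $a$ is at time $m$. Since $\dim G=10$, we can cut $\Omega_m$ into
$O(e^{20m})$ Borel pieces such that $y\in xO_{\epsilon e^{-2m}}$ whenever $x,y$
lie in the same piece. All these pieces and $X\setminus\Omega$ form a partition
$\calA$ modulo null sets. It has finite entropy because
$\sum m\,\nu(\Omega_m)\le1$ (Kac's lemma). Let
$\calA_n=\bigvee_{\abs{i}\le n}\calA a^i$.

Let $x\in\Omega\cap\Omega a^n$, and let $y$ lie in the $\calA_n$-atom of $x$.
Write $y=xb$ and $b_i=a^{-i}ba^i$, so that $ya^i=xa^ib_i$. Since
$xa^{-n}\in\Omega$, we may choose $b$ with $b_{-n}\in O_\epsilon$. Suppose that
$\abs{i}\le n$, $xa^i\in\Omega_m$ and $b_i\in O_\epsilon$. Injectivity forces
$b_i\in O_{\epsilon e^{-2m}}$. Conjugation by $a$ expands norms by at most
$e^2$, so $b_i,\dots,b_{i+m}\in O_\epsilon$. By induction $b_i\in O_\epsilon$
for all $\abs{i}\le n$. Taking $i=\pm n$ shows that the entries of $b$ linking
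different eigenspaces of $\omega$ are $O(e^{-n})$. Hence $b\in B_\delta$ with
$\delta\ll e^{-n}$.

So the points of a set of $\nu$-measure at least $1/2$ have $\calA_n$-atoms of
measure $O(e^{-n/120})$. Then $H_\nu(\calA_n)\ge n/240-O(1)$, and $\nu$ has
positive entropy. This is a contradiction.
\end{proof}

\section{Few exceptional returns}\label{sec:few}
For $g\in G$ put $W(g)=\Q^5\cap gP^\perp$. Then $W(\gamma g)=\gamma W(g)$ for
$\gamma\in\GG(\Q)$. Define
$$Z=\{\Gamma g\in X\mid W(g)\ne0\}.$$
We divide this set according to the exact value of $W(g)$. A rational translate
of one part is then equal to that part or disjoint from it, so no
lower-dimensional intersections have to be considered.

\begin{thm}\label{null}
We have $\mu(Z)=0$.
\end{thm}

\begin{proof}
There are countably many subspaces of $\Q^5$. Fix a nonzero positive definite
one, $W$, and consider the Borel set $Z_W=\{g\in G\mid W(g)=W\}$. By inner
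regularity of the $\Gamma$-invariant lift of $\mu$ to $G$, it suffices to prove
$\mu(\pi(C))=0$ for each compact $C\subset Z_W$.

One of $W$ and $W^\perp$ has dimension $k\in\{1,2\}$. Let $\xi$ be the exterior
product of an orthogonal basis of that space consisting of integer vectors.
The space is nondegenerate, so $q_\xi\ne0$. A rational element
$\gamma\in CC^{-1}$ preserves $W$ and $W^\perp$, and it acts on each with
determinant $\pm1$. Hence $\gamma.\xi=\pm\xi$.

Let $N\geq1$. The matrices of denominator at most $N^4$ form a closed discrete
set, and $CC^{-1}$ is compact. So $C$ has an open neighbourhood $U$ such that
every such matrix in $UU^{-1}$ already lies in $CC^{-1}$.
Proposition~\ref{machine} gives
$$\mu(\pi(C))^2\sum_{\substack{p_0<\ell\le N\\ q_\xi\not\equiv0\ (\ell)}}
\frac1\ell\ll1,$$
where $\ell$ runs over primes. The form $q_\xi$ does not depend on $N$, so the
sum diverges as $N\to\infty$.
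\end{proof}

\begin{cor}\label{few}
The measure $\tilde\mu$ has property \textup{(III)}.
\end{cor}

\begin{proof}
Almost every $x\in\tilde X$ has a representative $(g,s)\in G\times K_p$ with
$W(g)=0$. Suppose that $(m,s')$ fixes $x$, where $m$ lies in the subgroup
$\SO(3)$ of index $2$ in $M$. Then some $\gamma\in\GG(\Z[1/p])$ satisfies
$\gamma g=gm$ and $\gamma s=ss'$. The image of $m-1$ lies in $P^\perp$, so
$(\gamma-1)\Q^5\subset W(g)=0$. Thus $\gamma$, $m$ and $s'$ are trivial, and the
stabilizer of $x$ in $M\times G_p$ has order at most $2$.
\end{proof}

\section{Proof of Theorem \ref{main2}}\label{sec:last}
It remains to see that the non-uniform measures allowed by
Theorem~\ref{thm:EL} are carried by $Z$. We use the Borel density theorem in
the following form \cite[\S4.7]{Morris}: if $\Delta$ is discrete and of finite
covolume in a closed subgroup $H$ of $\mathrm{SL}_n(\R)$, then the Zariski
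closure of $\Delta$ contains every unipotent element of $H$.

\begin{lem}\label{homog}
Let $H<G$ be a closed subgroup containing $A$ and a noncompact connected
semisimple group. An $H$-invariant probability measure on an orbit $\Gamma gH$
either equals $dx$ or is carried by $Z$.
\end{lem}

\begin{proof}
The Lie algebra $\lieh$ of $H$ contains $\omega$, so it splits into eigenspaces
of $\operatorname{ad}\omega$:
$$\lieh=(e_0\wedge I_0)\oplus\R\omega\oplus\liem'\oplus(e_1\wedge I_1).$$
Here $I_0,I_1\subset P^\perp$, and $\liem'\subset\ext2P^\perp=\so(3)$ preserves
$I_0$ and $I_1$. Neither $I_0$ nor $I_1$ is zero. Otherwise $\lieh$ would have a
solvable ideal with quotient $\liem'$, and its semisimple subalgebras would be
compact. For nonzero $v\in I_0$ and $w\in I_1$ we have
$$[e_0\wedge v,e_1\wedge w]=-v\wedge w-(v,w)\omega,$$
so $v\wedge w\in\liem'$. Then $(v\wedge w)v=(v,w)v-Q(v)w$ lies in $I_0$, whence
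$w\in I_0$. Likewise $v\in I_1$. So $I_0=I_1$ and $\ext2I_0\subset\liem'$. Let
$J$ be the orthogonal complement of $I_0$ in $P^\perp$. We have shown that
$$\so(J^\perp)\subset\lieh\subset\so(J^\perp)\oplus\so(J),\qquad\dim J\le2.$$

If $J=0$ then $H$ contains the identity component $G^\circ$. This acts
transitively on $X$, because $G=G^\circ\cup\sigma G^\circ$ and
$\sigma\in\Gamma$. So the measure is $dx$.

Suppose that $J\ne0$. The group $H$ preserves $J$, which is the common kernel
of $[\lieh,\lieh]=\so(J^\perp)$. The group $\Delta=\Gamma\cap gHg^{-1}$ has
finite covolume in $gHg^{-1}$ and acts on $gJ$ through $\mathrm O(1)$ or
$\mathrm O(2)$. So its second derived group $\Delta''$ fixes $gJ$ pointwise. On
the other hand, $S=g\SO(J^\perp)^\circ g^{-1}$ is perfect and generated by
unipotent elements. By Borel density it lies in the Zariski closure of
$\Delta$, and hence in that of $\Delta''$. The fixed space of $S$ is $gJ$, so
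the fixed space of $\Delta''$ is exactly $gJ$. As $\Delta''$ consists of integer
matrices, $gJ$ is spanned by rational vectors. For $h\in H$ we have
$gJ=ghJ\subset ghP^\perp$, so $W(gh)\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $\mu\ne0$ be an $A$-invariant limit of Hecke eigenfunctions. Its translate
by $\sigma$ is another one. Let $\nu$ be the sum of the two, normalized to be a
probability measure. By Lemma~\ref{rec} and Corollaries~\ref{ent} and
\ref{few}, Theorem~\ref{thm:EL} applies to $\tilde\nu$.

Consider one of the resulting homogeneous measures, on an orbit of a group
$\tilde H$. That orbit is a countable union of orbits of the open subgroup
$\tilde H\cap(G\times K_p)$. The projection $H$ of this subgroup to $G$ is
closed, since $K_p$ is compact, and it satisfies the hypotheses of
Lemma~\ref{homog}. Projecting to $X$, we see that $\nu$ is an average of
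measures each of which equals $dx$ or is carried by $Z$. Theorem~\ref{null}
gives $\nu(Z)=0$, so $\nu=dx$.

Hence $\mu$ is absolutely continuous with respect to $dx$. Its density is
$A$-invariant, and so is constant by Moore's ergodicity theorem. The constant
is at most $1$ because $\mu(X)\le1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BL} J. Bourgain and E. Lindenstrauss, \emph{Entropy of quantum
limits}, Comm. Math. Phys. \textbf{233} (2003), 153--171.

\bibitem{CCH} W. Casselman, J. E. Cely and T. Hales, \emph{The spherical Hecke
algebra, partition functions, and motivic integration}, arXiv:1611.05773.

\bibitem{CL} G. Chenevier and J. Lannes, \emph{Automorphic forms and even
unimodular lattices}, Springer, 2019.

\bibitem{dFS1} A. de Faveri and Z. Shem-Tov, \emph{Non-escape of mass for
arithmetic quantum limits on hyperbolic $4$-manifolds}, arXiv:2405.04221.

\bibitem{dFS2} A. de Faveri and Z. Shem-Tov, \emph{Mass equidistribution for
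lifts on hyperbolic $4$-manifolds}, arXiv:2603.01817.

\bibitem{EL} M. Einsiedler and E. Lindenstrauss, \emph{On measures invariant
under diagonalizable actions: the rank-one case and the general low-entropy
method}, J. Mod. Dyn. \textbf{2} (2008), 83--128.

\bibitem{Kne} M. Kneser, \emph{Klassenzahlen definiter quadratischer Formen},
Arch. Math. \textbf{8} (1957), 241--250.

\bibitem{LW} S. Lang and A. Weil, \emph{Number of points of varieties in finite
fields}, Amer. J. Math. \textbf{76} (1954), 819--827.

\bibitem{Lin} E. Lindenstrauss, \emph{Invariant measures and arithmetic quantum
unique ergodicity}, Ann. of Math. \textbf{163} (2006), 165--219.

\bibitem{Mac} I. G. Macdonald, \emph{Spherical functions on a group of $p$-adic
type}, Ramanujan Institute, Madras, 1971.

\bibitem{Mane} R. Ma\~n\'e, \emph{A proof of Pesin's formula}, Ergodic Theory
Dynam. Systems \textbf{1} (1981), 95--102.

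\bibitem{Mar} S. Marshall, \emph{Upper bounds for Maass forms on semisimple
groups}, arXiv:1405.7033.

\bibitem{Morris} D. W. Morris, \emph{Ratner's theorems on unipotent flows},
University of Chicago Press, 2005.

\bibitem{RS} Z. Rudnick and P. Sarnak, \emph{The behaviour of eigenstates of
arithmetic hyperbolic manifolds}, Comm. Math. Phys. \textbf{161} (1994),
195--213.

\bibitem{Serre} J.-P. Serre, \emph{A course in arithmetic}, Springer, 1973.

\bibitem{SS3} Z. Shem-Tov and L. Silberman, \emph{Arithmetic quantum unique
ergodicity for products of hyperbolic $2$- and $3$-spaces}, arXiv:2206.05955.

\bibitem{SS4} Z. Shem-Tov and L. Silberman, \emph{Homogeneity of arithmetic
quantum limits for hyperbolic $4$-manifolds}, arXiv:2402.18218.

\bibitem{SV1} L. Silberman and A. Venkatesh, \emph{On quantum unique ergodicity
for locally symmetric spaces}, Geom. Funct. Anal. \textbf{17} (2007), 960--998.

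\bibitem{SV2} L. Silberman and A. Venkatesh, \emph{Entropy bounds and quantum
unique ergodicity for Hecke eigenfunctions on division algebras},
arXiv:1606.02267.

\bibitem{Sound} K. Soundararajan, \emph{Quantum unique ergodicity for
$\mathrm{SL}_2(\Z)\bs\HH$}, Ann. of Math. \textbf{172} (2010), 1529--1538.

\end{thebibliography}
\end{document}
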